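\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}{Claim}[theo]
\newtheorem*{prob}{Open problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\eg}{\operatorname{eg}}

\title{A linear bound for the minimal excluded minors\\ for a nonorientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every surface has finitely many minimal excluded minors. Houdaigoui and Kawarabayashi recently stated the bound $g^{2+o(1)}$ on their order, where $g$ is the Euler genus of the surface, and asked for an almost linear bound. Their proof takes for granted that the excluded minor has Euler genus greater than $g$. We give a short proof of the optimal bound $O(g)$ for all excluded minors with this property, and for all excluded minors for a nonorientable surface.

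The property can fail. Known theorems on projective-planar graphs show that orientable surfaces have excluded minors of Euler genus $1$ and order $\Omega(g^2)$. When the surface is orientable and the excluded minor has Euler genus at most $g$, we prove no upper bound, and the argument of Houdaigoui and Kawarabayashi does not apply either.
\end{abstract}

\section{Introduction}

A graph is a \emph{(minimal) excluded minor} for a surface $S$ if it does not embed in $S$ while all its proper minors do. The sphere has two excluded minors, and the projective plane has 35 \cite{Arc81}. Archdeacon and Huneke \cite{AH} proved that the list is finite for every nonorientable surface, and Robertson and Seymour \cite{GM8} proved it for every surface. Thomassen \cite{Tho} and Mohar \cite{Moh} later found shorter proofs. The first explicit bound is due to Seymour.

\begin{theo}[\cite{Sey}]\label{seymour}
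An excluded minor for a surface of Euler genus $g$ has at most $2^{2^k}$ vertices, where $k=(3g+9)^9$.
\end{theo}

Houdaigoui and Kawarabayashi gave the bound $g^{O(\log^3 g)}$ in \cite{HK1}, and then stated the following.

\begin{theo}[\cite{HK2}]\label{hk}
An excluded minor for a surface of Euler genus $g$ has at most $g^2(\log g)^{O((\log\log g)^3)}$ vertices.
\end{theo}

Write $\eg(G)$ for the Euler genus of a graph $G$. The proof of Theorem~\ref{hk} starts from the assertion that the excluded minor satisfies $\eg(G)>g$; see the opening of \cite[Section 4]{HK2}, and its use in \cite[Corollary 5.7]{HK2}. Our main result covers all these graphs, with a better bound.

\begin{theo}\label{main}
There is an absolute constant $c$ with the following property. Let $G$ be an excluded minor for a surface $S$ of Euler genus $g$. If $S$ is nonorientable, or if $\eg(G)>g$, then $G$ has at most $c(g+1)$ vertices and edges.
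\end{theo}

The disjoint union of $g+1$ copies of $K_5$ shows that this is optimal up to the value of $c$. The hypothesis cannot be dropped, as follows at once from theorems of Fiedler, Huneke, Richter and Robertson \cite{FHRR} and of Randby \cite{Ran}.

\begin{prop}\label{lower}
For every even $g\ge2$, the orientable surface of Euler genus $g$ has an excluded minor $G$ with $\eg(G)=1$ and $|V(G)|\ge\frac23g^2$.
\end{prop}

\paragraph{Scope.}
We therefore fall short of Theorem~\ref{hk} as it is worded: we do not treat the case where $S$ is orientable and $\eg(G)\le g$. The proof in \cite{HK2} omits this case too, and its lemmas do not extend to it. Indeed, the graphs of Proposition~\ref{lower} have $\Omega(g)$ disjoint nested contractible cycles in an embedding of minimum Euler genus, whereas \cite[Corollary 5.6]{HK2} allows only $O(\log g)$. The question in \cite{HK2} of an almost linear bound has a positive answer for nonorientable surfaces and a negative answer for orientable ones.

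\paragraph{Technical contributions over \cite{HK2}.}
We keep one idea from \cite{HK1,HK2}: genus grows geometrically along nested cycles, so that a planar part with $k$ attachments contains only $O(\log k)$ of them. It refines arguments of Seymour \cite{Sey} and Thomassen \cite{Tho}. We prove it afresh, and only for disjoint cycles. Pinched cycles, homotopic cycles, fans, and bounds on degrees and face sizes are all replaced by one pigeonhole argument. That argument needs no good bound, because we apply it only to separations of constant order. No result of \cite{Sey,HK1,HK2} is used, and neither is the finiteness of the list of excluded minors.

The other techniques also have precedents. Pigeonholing along linked separations appears in \cite{Sey,Lag,Moh}. The surgery in Lemma~\ref{sectors} is in the spirit of Archdeacon's work on amalgamations \cite{Arc86}. The recursion in Section~\ref{sec:patch} is the one used for protrusion decompositions \cite{FLST}, and Lemma~\ref{cut} is a version of the planarization method of \cite{AD,Epp}.

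\section{Overview of the proof and the paper}

The theorem reduces to the case of an excluded minor $G$ for a nonorientable surface. We study \emph{patches}: planar parts of $G$ that are attached to the rest through a set of terminals.

\begin{itemize}
\item \textbf{A patch with $k$ terminals has $O(\log k)$ nested cycles free of terminals (Proposition~\ref{nested}).} Hence its treewidth is $O(\sqrt k\log k)$.
\item \textbf{Chains of separations of bounded order and genus have bounded length (Proposition~\ref{chain}).} In a long chain, two sides would fit into the same surfaces with boundary, and one could replace the other.
\item \textbf{A patch with $k$ terminals has $O(k)$ edges (Proposition~\ref{linear}).} The first step lets us split it into patches with a constant number of terminals, and the second bounds their size.
\item \textbf{All of $G$ is a patch with $\varepsilon|E(G)|+O(g/\varepsilon)$ terminals (Lemma~\ref{cut}).} A small constant $\varepsilon$ then gives $|E(G)|=O(g)$.
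\end{itemize}

Sections~\ref{sec:def} and~\ref{sec:prelim} fix notation and collect basic facts. Section~\ref{sec:tools} carries out the first two steps, Section~\ref{sec:patch} the third, and Section~\ref{sec:main} the last.

\section{Definitions and Notation}\label{sec:def}

\subsubsection*{Graphs}
Excluded minors are simple and have no isolated vertices. For $X\subseteq E(G)$, let $G[X]$ be the subgraph formed by the edges of $X$ and their ends. Let $\partial X$ be the set of vertices incident both with an edge in $X$ and with an edge outside $X$. A \emph{separation} of a graph $H$ is a pair $(H_1,H_2)$ of edge-disjoint subgraphs with union $H$. Its \emph{order} is $|V(H_1\cap H_2)|$.

\subsubsection*{Surfaces}
Surfaces are compact, connected and without boundary unless we say otherwise. \emph{Genus} means Euler genus, and $N_g$ is the nonorientable surface of genus $g$. Embeddings need not be cellular. Adding crosscaps shows that every graph $H$ with $\eg(H)<g$ embeds in $N_g$. The \emph{rotation} at a vertex is the cyclic order of its edges, and a \emph{corner} is the angle between two consecutive edges.

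Let $Y$ be a compact subpolyhedron of a surface, for instance an embedded graph. Take a regular neighborhood of $Y$, cap its boundary circles with disks, and let $\gamma(Y)$ be the sum of the genera of the resulting surfaces. Equivalently, $\gamma(Y)$ is the rank of the intersection form on $H_1(Y;\mathbb Z_2)$.

\section{Preliminary results}\label{sec:prelim}

\subsection{Basic results on graphs on surfaces}

\begin{lem}\label{basic}
Let $Y$ be a subpolyhedron of a surface of genus $g$.
\begin{enumerate}
\item[(i)] A neighborhood of $Y$ embeds in a surface of genus $\gamma(Y)$.
\item[(ii)] If $Y_1,\dots,Y_p\subseteq Y$ are pairwise disjoint, then $\sum_i\gamma(Y_i)\le\gamma(Y)\le g$.
\item[(iii)] Identifying two vertices of a graph raises its genus by at most $2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take the connected sum of the capped components. For (ii), the form on $H_1(Y;\mathbb Z_2)$ pulls back to a block diagonal form on $\bigoplus_iH_1(Y_i;\mathbb Z_2)$, and it is itself pulled back from the surface. For (iii), join the two vertices by an edge along a new handle and contract it.
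\end{proof}

Besides Menger's theorem and the classification of compact surfaces, we use three classical facts.

\begin{theo}\label{classical}\leavevmode
\begin{enumerate}
\item[(i)] \textup{\cite{Tut}} In a simple $3$-connected plane graph, every face is bounded by an induced cycle whose deletion leaves a connected graph. In particular, the drawing on the sphere is unique.
\item[(ii)] \textup{\cite[(6.2)]{RST}} A planar graph with no $s\times s$ grid minor has treewidth at most $6s-5$.
\item[(iii)] \textup{\cite[(2.6)]{GM2}} If $H$ has treewidth less than $w$ and $T\subseteq V(H)$, then $H$ has a separation $(H_1,H_2)$ of order at most $w$ with $|T\setminus V(H_i)|\le\frac23|T|$ for $i=1,2$.
\end{enumerate}
\end{theo}

\subsection{Separators in $G$}

From now until Proposition~\ref{nonor}, $G$ is an excluded minor for $N_g$, where $g\ge1$. No constant will depend on $G$ or $g$. Since $G$ does not embed in $N_g$ but $G-e$ does for every edge $e$, we have
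\begin{equation}\label{genus}
g\le\eg(G)\le g+2.
\end{equation}

\begin{lem}\label{twosep}
Let $B$ be a component of $G-U$, where $|U|\le2$ and every vertex of $U$ has a neighbor in $B$. Then the subgraph induced by $V(B)\cup U$ is nonplanar once the vertices of $U$ are made adjacent.
\end{lem}

\begin{proof}
Suppose it is planar. Contract $B$ into a vertex of $U$, or delete $B$ if $U$ is empty, and embed this proper minor in $N_g$. Then $B$ can be restored in a small disk beside the edge or vertex on $U$, or inside a face if $U$ is empty. So $G$ embeds in $N_g$, a contradiction.
\end{proof}

\begin{lem}\label{saving}
Let $X\subseteq E(G)$, let $K=G[E(G)\setminus X]$ be embedded in $N_g$, and let $Y\subseteq N_g$ be disjoint from $K$. Then $\gamma(Y)\le\eg(G[X])+2|\partial X|$.
\end{lem}

\begin{proof}
By \eqref{genus} and Lemma~\ref{basic},
$\gamma(K)+\gamma(Y)\le g\le\eg(G)\le\gamma(K)+\eg(G[X])+2|\partial X|$.
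\end{proof}

\begin{defi}[Patch]
A \emph{patch} is a planar graph $H$ with a set $T\subseteq V(H)$ of \emph{terminals}, such that identifying some terminals with each other turns $H$ into a subgraph of $G$, and every nonterminal has the same degree in $H$ as in $G$. The \emph{order} of the patch is $|T|$.
\end{defi}

We regard $E(H)$ as a subset of $E(G)$. A patch of order at most $k$ satisfies
\begin{equation}\label{patch}
|\partial E(H)|\le k\qquad\text{and}\qquad\eg(G[E(H)])\le2k.
\end{equation}
If $(H_1,H_2)$ is a separation of $H$, then each $H_i$ is a patch with terminal set $(T\cap V(H_i))\cup V(H_1\cap H_2)$.

\section{Structural tools for the main proof}\label{sec:tools}

\subsection{Nested cycles}

\begin{prop}\label{nested}
Let $H$ be a patch of order at most $k$, where $k\ge2$, drawn in the plane. Suppose that disjoint cycles $C_1,\dots,C_R$ of $H$ bound closed disks $D_1\subset\dots\subset D_R$, and that $D_R$ contains no terminal. Then $R=O(\log k)$.
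\end{prop}

\begin{proof}
Let $H_i$ be the subgraph of $G$ drawn in $D_i$. Choose an edge $e$ of $C_1$, embed $G-e$ in $N_g$, and put $a_i=\gamma(H_i-e)$. Throughout, $\gamma$ refers to this embedding, and faces refer to the plane drawing. No vertex of $H_R$ is incident with an edge outside $H$, so Lemma~\ref{saving} and \eqref{patch} give $a_R\le4k$. We will prove that
\begin{equation}\label{growth}
a_{j+2}\ge a_{j-3}+\max\{1,\,a_{j-3}/36\}\qquad(4\le j\le R-2).
\end{equation}
This yields $a_{6+5s}\ge(37/36)^s$ whenever $s\ge0$ and $6+5s\le R$, and the proposition follows.

Fix $j$, and let $A$ be the closed annulus between $C_{j-2}$ and $C_{j+2}$. For a vertex $v$ of $C_j$, consider the faces that contain $v$ or share a vertex with a face containing $v$. They all lie in $A$. Let $B(v)$ be the union of their boundaries. Call $v$ \emph{good} if $\gamma(B(v))=0$, and \emph{bad} otherwise. An edge is \emph{good} if it lies on $C_j$ and both its ends are good.

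\begin{claim}\label{rigid}
Let $Q$ be a path of good edges. The edges of $G$ that meet $Q$ leave it in the same order and on the same sides in $N_g$ as in the plane, up to a reflection.
\end{claim}

\begin{proof}[Proof of the claim]
Form a plane graph $\hat H$ from $H_R$ by adding a vertex adjacent to all of $C_R$. This graph is $3$-connected. Otherwise a minimum separator $U$ has $|U|\le2$, and some component of $\hat H-U$ avoids the wheel formed by $C_R$ and the new vertex. That component contradicts Lemma~\ref{twosep}; when $|U|=2$, a path through another component stands for the edge on $U$.

Let $f$ be the cycle bounding a face at a good vertex $v$. By Theorem~\ref{classical}(i), $f$ is induced and $\hat H-V(f)$ is connected. So the face of $\hat H-V(f)$ that contains $f$ has a connected boundary $W$. The graph $W$ contains every neighbor of $V(f)$, and both $W$ and the edges from $f$ to $W$ lie in $B(v)$. As $\gamma(B(v))=0$, a neighborhood of $B(v)$ in $N_g$ embeds in the sphere, where $W$ lies on one side of $f$. Hence $f$ is two-sided in $N_g$, and no edge leaves it on the other side.

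This holds for every face at $v$, and $v$ has degree at least $3$, so the two rotations at $v$ agree up to reversal. Applied to a face containing an edge of $Q$, it also shows that the reversals at the two ends of that edge are consistent.
\end{proof}

Let $F$ be a maximal set of bad vertices whose graphs $B(v)$ are pairwise disjoint. These graphs are also disjoint from $H_{j-3}$, so Lemma~\ref{basic}(ii) gives
\[a_{j+2}\ge a_{j-3}+|F|.\]
It remains to show that $|F|\ge1$ and $a_{j-3}\le36|F|$.

Suppose that $F$ is empty, so that every vertex of $C_j$ is good. Let $Q$ be $C_j$ minus one edge. Erase from $N_g$ the vertices and edges that lie strictly inside $C_j$ in the plane. By Claim~\ref{rigid}, there is now a thin disk along one side of $Q$ that meets the remaining graph exactly in $Q$. The erased part, together with $e$, can be drawn in this disk. Then $G$ embeds in $N_g$, a contradiction. So $|F|\ge1$.

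Let $H^+$ be obtained from $H_R$ by adding a vertex in each face in $A$ and joining it to the vertices of that face.

\begin{claim}
There is a cycle $\Gamma$ of $H^+$ that lies in $A$, encloses $D_{j-3}$, and has at most $18|F|$ edges that are not good.
\end{claim}

\begin{proof}[Proof of the claim]
For each bad vertex $u$, the graph $B(u)$ meets $B(v)$ for some $v\in F$. So $H^+$ has a walk $P_u$ in $A$, of length at most $8$, from $u$ to $F$. For consecutive bad vertices $u,u'$ on $C_j$, define a \emph{leg} by following $P_u$ backwards, then $C_j$ from $u$ to $u'$, and then $P_{u'}$. A leg has at most $18$ edges that are not good.

Regard the legs as the edges of a multigraph on $F$. They form a closed trail that winds once around $A$. Decompose this trail into cycles. One of them has odd winding number, and it has at most $|F|$ legs. The corresponding closed walk in $H^+$ contains a cycle with odd winding number, which we take as $\Gamma$.
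\end{proof}

Since $C_j$ has a bad vertex, some edge of $\Gamma$ is not good. Delete from $\Gamma$ all such edges and the added vertices. This leaves disjoint paths $Q_1,\dots,Q_t$, possibly single vertices, with $1\le t\le18|F|$.

Let $K$ be obtained from $G$ by deleting the vertices and edges strictly inside $\Gamma$. By Claim~\ref{rigid}, there are disjoint thin disks $\Delta_i\subseteq N_g$ such that $\Delta_i\cap K=Q_i$ lies on the boundary of $\Delta_i$. If $Q_i$ is a single vertex, any corner serves. The set $K\cup\Delta_1\cup\dots\cup\Delta_t$ is disjoint from $H_{j-3}$, so by Lemma~\ref{basic} it embeds in a surface of genus at most $g-a_{j-3}$.

On a separate sphere, draw the deleted part inside $\Gamma$, and take disjoint thin disks $\Delta_i'$ along the paths $Q_i$ outside $\Gamma$. Remove the interiors of all the disks $\Delta_i$ and $\Delta_i'$. Glue the boundary of $\Delta_i$ to that of $\Delta_i'$ so that the two copies of $Q_i$ coincide. This embeds $G$ in a surface of genus at most $g-a_{j-3}+2(t-1)$. By \eqref{genus}, $a_{j-3}\le2(t-1)\le36|F|$, which proves \eqref{growth}.
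\end{proof}

\subsection{Nested separations}

Let $H$ and $K$ be edge-disjoint graphs that share at most $k$ vertices, each incident with edges of both. We again call these vertices terminals. In an embedding of $H\cup K$, a \emph{sector} is a maximal interval of edges of $H$ in the rotation at a terminal.

Thicken $H$ slightly to a closed region that meets $K$ only in the terminals, and that consists near each terminal of one wedge for each sector. If the wedges are regarded as disjoint, this region is a compact, possibly disconnected surface $\Sigma$ with boundary. We call $\Sigma$ the \emph{thickening} of $H$, and we \emph{mark} the tips of the wedges. The marked points cut the boundary circles that contain them into \emph{arcs}, and there are as many arcs as sectors.

\begin{lem}\label{sectors}
If $H\cup K$ embeds in $N_g$, then it has an embedding in $N_g$ with at most $4k^2$ sectors.
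\end{lem}

\begin{proof}
Take an embedding with as few sectors as possible. Each arc is a curve in $N_g$ that meets the graph only in its ends. Each end lies in a corner between an edge of $H$ and an edge of $K$.

\emph{At most $k$ arcs are loops.} Suppose that an arc has both ends at a terminal $u$. If its ends belong to different sectors, divert the edges of one sector along the arc, so that they enter $u$ next to the other. This saves a sector, which is impossible.

So the ends belong to the same sector, and the arc is a two-sided closed curve that separates this sector from the other edges at $u$. Cut along the curve and cap both sides, splitting $u$ in two. We recover an embedding in $N_g$ by removing a small disk from a corner at each copy of $u$ and gluing the two boundaries suitably, with the copies identified. The corners can be chosen freely. If $u$ had a second sector, we could thus merge the two. Hence $u$ has only one sector, and it carries only one loop.

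\emph{At most $8$ arcs join two given terminals $u\ne v$.} Fix local orientations at $u$ and $v$. Each end of an arc either precedes or follows its wedge, which sorts the arcs from $u$ to $v$ into four types. Suppose that three arcs have the same type. Any two of them form a simple closed curve, and these three curves sum to zero modulo $2$. So one of them, say $\Gamma=\alpha\cup\beta$, has even intersection number with a fixed one-sided curve.

Because the types agree, $\Gamma$ is two-sided. One side of $\Gamma$ contains $\Sigma$ along $\alpha$ but not along $\beta$, and the other contains $\Sigma$ along $\beta$ but not along $\alpha$. Cut along $\Gamma$, and reglue by a reflection of $\Gamma$ that fixes $u$ and $v$ and exchanges $\alpha$ and $\beta$. The graph is still embedded, and two sectors have merged at each of $u$ and $v$.

The new surface is connected and has the same Euler characteristic. It is also nonorientable: if $N_g\setminus\Gamma$ were orientable, every one-sided curve would have odd intersection number with $\Gamma$. So the new surface is $N_g$, a contradiction.

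In total there are at most $k+8\binom k2\le4k^2$ arcs.
\end{proof}

A \emph{pattern} is a compact, possibly disconnected surface, possibly with boundary, with finitely many marked boundary points, each labeled by an element of $\{1,\dots,k\}$. A graph with labeled terminals \emph{fits} a pattern if its terminals can be split into copies so that it embeds with each copy at a marked point carrying the same label, and otherwise avoids the boundary.

Let $\mathcal P_k$ be the set of patterns with total genus at most $4k$, at most $4k^2$ marked points, a marked point on every boundary circle, and no component that is a sphere. Up to homeomorphisms preserving marks and labels, $\mathcal P_k$ is finite.

\begin{prop}\label{chain}
For every integer $k\ge1$ there is a number $n(k)$ with the following property. If $X\subseteq E(G)$ and $\eg(G[X])\le2k$, then there is no chain $X_1\subsetneq\dots\subsetneq X_{n(k)}\subseteq X$ with $|\partial X_i|\le k$ for all $i$.
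\end{prop}

\begin{proof}
Let $p=2^{|\mathcal P_k|}+1$ and $n(k)=p^{k+1}$, and suppose that such a chain exists. Choose the least $j\ge0$ for which $X$ contains a chain of $p^{j+1}$ distinct sets, all with boundary of size at most $j$. Then $j\le k$.

Divide this chain into $p^j$ blocks of $p$ consecutive sets. If every block had a set $Z$ between its first and last members with $|\partial Z|<j$, these sets would contradict the choice of $j$. So there is a block, which we rename $X_1\subsetneq\dots\subsetneq X_p$, such that $|\partial Z|\ge j$ whenever $X_1\subseteq Z\subseteq X_p$. In particular $|\partial X_i|=j$ for all $i$.

By Menger's theorem, there are $j$ disjoint paths, possibly single vertices, from $\partial X_1$ to $\partial X_p$ with edges in $X_p\setminus X_1$. Each path meets each $\partial X_i$, and so meets it exactly once. Label the vertices of $\partial X_i$ by the indices of their paths, and take them as the terminals of $G[X_i]$. By the choice of $p$, there are $s<t$ such that $G[X_s]$ and $G[X_t]$ fit the same members of $\mathcal P_k$.

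Contract the segments of the paths between $\partial X_s$ and $\partial X_t$, and delete the rest of $X_t\setminus X_s$. We obtain a proper minor $H\cup K$ of $G$, in which $H=G[X_s]$ and $K=G[E(G)\setminus X_t]$ are glued along equal labels. Embed it in $N_g$ as in Lemma~\ref{sectors}. Let $\Sigma$ be the thickening of $H$, and let $\hat\Sigma$ be obtained by capping the boundary circles that have no marked point.

Trimming the tips of the wedges makes $\Sigma$ disjoint from $K$. So Lemma~\ref{saving}, applied to $X_t$, shows that $\hat\Sigma$ has total genus at most $4k$. A sphere in $\hat\Sigma$ would contain a planar component of $G$, contrary to Lemma~\ref{twosep}. Hence $\hat\Sigma\in\mathcal P_k$.

Since $G[X_s]$ fits $\hat\Sigma$, so does $G[X_t]$. Removing small disks that miss the drawing shows that $G[X_t]$ fits $\Sigma$. Drawing it there in place of $H$ embeds $G$ in $N_g$, a contradiction.
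\end{proof}

\section{Bound on the size of a patch}\label{sec:patch}

\begin{lem}\label{split}
There is an integer $k_0\ge48$ such that, for every real $k\ge k_0$, every patch of order at most $k$ has a separation into two patches of orders at most
\[k_1=\alpha k+\tfrac1{12}k^{3/4}\qquad\text{and}\qquad k_2=(1-\alpha)k+\tfrac1{12}k^{3/4}\]
for some $\alpha\in[\frac13,\frac23]$. In particular, $k/3\le k_1,k_2\le3k/4$.
\end{lem}

\begin{proof}
Draw the patch on the sphere. Let $q=\lceil\sqrt{k+1}\,\rceil$, and let $R=O(\log k)$ exceed the bound of Proposition~\ref{nested}. Suppose that the patch has a $2Rq\times2Rq$ grid minor. The grid is a subdivision of a $3$-connected graph, so its drawing is the standard one. It therefore gives $q^2>k$ disjoint closed disks, each bounded by the outermost of $R$ disjoint nested cycles of the patch. One of these disks contains no terminal, contrary to Proposition~\ref{nested}.

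By Theorem~\ref{classical}(ii), the treewidth is thus $O(\sqrt k\log k)$. For large $k$, Theorem~\ref{classical}(iii) gives a separation of order at most $\frac1{12}k^{3/4}$ that is balanced for the terminals, as required.
\end{proof}

\begin{prop}\label{linear}
There is an integer $b$ such that, for every $k\ge k_0$, every patch of order at most $k$ has at most $bk$ edges.
\end{prop}

\begin{proof}
Put $b=2^{n(k_0)+1}$. Consider first a patch of order at most $k_0$ with $m\ge1$ edges. Split it by Lemma~\ref{split} and keep a side with at least $m/2$ edges. Delete one edge of that side and make its ends terminals. The new patch has order at most $\frac34k_0+2\le k_0$, and it has $m'$ edges with $m/2-1\le m'<m$. If $m\ge b$, repeating this step produces a chain of $n(k_0)$ edge sets, which by \eqref{patch} contradicts Proposition~\ref{chain}. So $m<b$.

Now let $\phi(k)=k-k^{3/4}$. We show, by induction on $\lceil\log_{4/3}k\rceil$, that for real $k\ge k_0/3$ a patch of order at most $k$ has at most $b\,\phi(k)$ edges. For $k\le k_0$ this follows from the first paragraph, since $\phi(k)\ge1$. For $k>k_0$, apply Lemma~\ref{split}. As $\alpha^{3/4}+(1-\alpha)^{3/4}\ge\frac76$ on $[\frac13,\frac23]$, we have
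\[\phi(k_1)+\phi(k_2)\le k+\tfrac16k^{3/4}-\tfrac76k^{3/4}=\phi(k),\]
which completes the induction.
\end{proof}

\section{Main proof}\label{sec:main}

\subsection{Cutting $G$ into a patch}

\begin{lem}\label{cut}
Let $m=|E(G)|$. For every integer $r\ge1$, there is a patch of order at most $6m/r+6(g+2)r$ that contains all edges of $G$.
\end{lem}

\begin{proof}
Embed $G$ in a surface of genus at most $g+2$. Expand each vertex of degree $d$ into a path on $d$ vertices, each receiving one of the edges, in the order of the rotation. This gives an embedded graph $G^*$ with $2m$ vertices and maximum degree at most $3$.

Take a breadth-first search tree in each component. The \emph{level} of a vertex is its depth, and the level of an edge is the larger level of its ends. Some residue class of levels modulo $r$ contains at most $2m/r$ vertices; put them in a set $Z$. The other levels form \emph{bands} of fewer than $r$ consecutive levels, and no edge joins two bands.

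Scan the non-tree edges by increasing level. Select an edge if its fundamental cycle is not homologous, modulo $2$, to a sum of the fundamental cycles already selected. At most $g+2$ edges are selected. For each selected edge whose level lies in a band, add to $Z$ the vertices of its fundamental cycle in that band. Now $|Z|\le2m/r+2r(g+2)$.

Let $C$ and $C'$ be cycles of $G^*-Z$ in the same band. Then $C'$ is homologous to a sum of selected cycles whose edges have levels in this band or before it. Each of these is disjoint from $C$, because it either misses the band or meets it only in $Z$. So $C$ and $C'$ have intersection number zero. Cycles in different bands are disjoint. Hence $\gamma(G^*-Z)=0$, and $G^*-Z$ is planar.

In $G^*$, split each vertex of $Z$ into at most three vertices of degree one. The result is planar. Contract the edges of the expansion paths, and take as terminals the vertices that contain a copy of a vertex of $Z$. This is a patch of order at most $3|Z|$.
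\end{proof}

\subsection{Bound on the order of $G$}

\begin{prop}\label{nonor}
Every excluded minor $G$ for $N_g$ has $O(g)$ edges.
\end{prop}

\begin{proof}
Apply Lemma~\ref{cut} with $r=12b$. By Proposition~\ref{linear},
\[m\le b\bigl(k_0+6m/r+6(g+2)r\bigr)=bk_0+m/2+72b^2(g+2).\]
Hence $m\le2bk_0+144b^2(g+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $G$ has no isolated vertices, it suffices to count edges. If $S$ is nonorientable, Proposition~\ref{nonor} applies.

Suppose that $\eg(G)>g$. By Lemma~\ref{basic}, the disjoint union of $G$ and $K_5$ has genus at least $g+2$. So it has a minor $G^+$ that is an excluded minor for $N_{g+1}$. If $G'$ is a proper minor of $G$, then the disjoint union of $G'$ and $K_5$ embeds in the connected sum of $S$ and the projective plane, which is $N_{g+1}$. Therefore $G^+$ contains all of $G$, and Proposition~\ref{nonor} gives $|E(G)|\le|E(G^+)|=O(g+1)$.
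\end{proof}

\subsection{Orientable surfaces}

The \emph{face-width} of an embedded graph is the least number of points in which a noncontractible closed curve meets it. We use two theorems on graphs embedded in the projective plane with face-width $r\ge3$. Such a graph embeds in the orientable surface with $h$ handles if and only if $h\ge\lfloor r/2\rfloor$ \cite{FHRR}. If the embedding is minor-minimal with face-width $r$, then the graph has exactly $2r^2-r$ edges \cite{Ran}.

\begin{proof}[Proof of Proposition~\ref{lower}]
Take a minor-minimal embedding of face-width $r=g+2$, and let $G$ be its graph. Then $G$ needs $g/2+1$ handles. Deleting or contracting an edge lowers the face-width to $g+1$, after which $g/2$ handles suffice. So $G$ is an excluded minor for the orientable surface of Euler genus $g$, and $\eg(G)=1$. Since $G$ is simple, Euler's formula gives $3|V(G)|\ge|E(G)|=2r^2-r\ge2g^2$.
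\end{proof}

The $\Omega(g)$ nested cycles mentioned in the introduction exist in every embedding of face-width $g+2$; see \cite[Section 5.5]{MT}.

\section{Conclusion}\label{sec:conclusion}

The largest excluded minors for $N_g$ have order $\Theta(g)$. The constant in our proof is computable but very large, because Proposition~\ref{chain} counts sets of patterns.

Nonorientability is used in two ways. The lower bound in \eqref{genus} lets us discard every embedding of genus less than $g$, whatever its orientability, and the surgery in Lemma~\ref{sectors} reglues by a reflection. For an orientable surface one must also pay for reversing the orientation along a curve, at a cost that grows with the length of the curve \cite{FHRR,MS}. This is the source of the quadratic examples. Theorem~\ref{seymour} still applies to the remaining case, and it would be interesting to know whether these examples are extremal.

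\begin{prob}
Does every excluded minor for the orientable surface of Euler genus $g$ have order $O(g^2)$, or at least $g^{2+o(1)}$?
\end{prob}

\end{document}
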